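\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}
\newtheorem{Example}{Example}
\newtheorem*{QA}{Question A}
\newtheorem*{QB}{Question B}

\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}

\title{Maps of Small Energy and Conjugacy Rigidity\\ for Products with a Curved Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the conjugacy rigidity theorem of Croke and Kleiner from Euclidean factors to curved ones. A closed Riemannian manifold whose universal cover splits off, invariantly, a nonpositively curved surface, a real hyperbolic space, or one of several families of higher rank symmetric spaces is determined up to isometry by the $C^1$ conjugacy class of its geodesic flow. Nothing is assumed about the curvature of the other factor or of the competing manifold. In particular, the product of a closed hyperbolic manifold with any closed Riemannian manifold is conjugacy rigid.
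\end{abstract}

\section{Introduction}

Let $M$ and $M_0$ be closed connected Riemannian manifolds with unit tangent bundles $SM$ and $SM_0$. A {\em conjugacy} between them is a $C^1$ diffeomorphism $SM\to SM_0$ which commutes with the geodesic flows. One calls $M_0$ {\em conjugacy rigid} if every $M$ which admits such a conjugacy is isometric to $M_0$. This can fail: Weinstein observed that Zoll surfaces of the same period have conjugate geodesic flows (see \cite[Chapter 4]{Be}).

Most positive results require curvature assumptions. Otal \cite{O} and Croke \cite{C} treated nonpositively curved surfaces, and Besson, Courtois and Gallot \cite{BCG} treated negatively curved locally symmetric spaces. Croke, Eberlein and Kleiner \cite{CEK} proved rigidity in higher rank, and in particular for products, provided that both $M$ and $M_0$ are nonpositively curved. The notable exception is a theorem of Croke and Kleiner \cite{CK}: every closed manifold with a nonzero parallel vector field is conjugacy rigid. Thus $S^1\times Z$ is rigid for every closed $Z$, even if $Z$ is not.

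This leaves the problem of whether the circle can be replaced by a curved factor. For instance, let $\Sigma$ be a closed hyperbolic surface. Is $\Sigma\times S^2$ conjugacy rigid? It has conjugate points and no parallel vector field, so none of the theorems above applies. As far as we know, the answer was not known even in this case.

In this paper we show that $N\times Z$ is conjugacy rigid for {\em every} closed $Z$ of positive dimension when $N$ is a nonpositively curved surface, a real hyperbolic manifold, or a compact quotient of the symmetric space of $SL_k(\R)$, $SL_k(\mathbb H)$, $Sp_{2k}(\R)$ or a complex simple Lie group. As in \cite{CK}, the product may be twisted. The precise statement is Theorem B in Section 2. We do not settle the case of an arbitrary nonpositively curved $N$, and we do not treat conjugacies which are merely continuous.

Let us recall why a parallel vector field helps. The idea goes back to \cite{CK} and to the proof of the Hopf Conjecture by Burago and Ivanov \cite{BI1}. Along a geodesic of an $m$--dimensional product $\R\times Z$ the first coordinate grows linearly, and the mean square of its slope is $1/m$. On the competing manifold there is a $1$--Lipschitz function with the same growth along corresponding geodesics. The mean square of its derivative is at most $1/m$. There is no room for the derivative to oscillate, so the function is affine and the metric splits.

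Now replace $\R$ by an $n$--dimensional Hadamard manifold $X$. The function above is obtained by taking a supremum, and no such operation produces $1$--Lipschitz maps to $X$. However, the averaging only needs a map $F$ whose differential has Hilbert--Schmidt norm at most $\sqrt n$, the value for the projection $X\times Z\to X$. Any larger constant would be useless.

In Section 1 we construct such maps (Theorem A). Following the projections of Burago and Ivanov \cite{BI2,BI3}, we first transfer a family of $1$--Lipschitz functions from $X$ to the domain, and then recover a point of $X$ from their values. The projections in \cite{BCG,BI3} are designed to control a Jacobian. We need sharp control of the full energy, on a domain of arbitrary dimension. For surfaces and real hyperbolic spaces we get it by using distances to totally geodesic hypersurfaces. For the other spaces we use linear representations.

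A second difficulty is that a conjugacy need not preserve Liouville measure, while the flow of a product is not ergodic. In Section 2.1 we use the shearing of the flow to show that the one average we need is preserved nonetheless. In Section 2.2 we split the universal cover of $M$. Finally, in Section 2.3, we recover the metric of the second factor from the geodesics which move very slowly in it.

\section{Maps of small energy}

\subsection{Admissible Hadamard manifolds}

We call a Hadamard manifold $X$ {\em admissible} if, up to scale, it is one of the following:
\begin{enumerate}
\item[(a)] a surface which is not flat;
\item[(b)] a real hyperbolic space;
\item[(c)] the symmetric space of a complex simple Lie group;
\item[(d)] the symmetric space of $SL_j(\R)$, $SL_j(\mathbb H)$ or $Sp_{2j}(\R)$, $j\geq 2$.
\end{enumerate}
Here $\mathbb H$ denotes the quaternions. We always write $n=\dim X$. A Lipschitz map $F$ between Riemannian manifolds is differentiable almost everywhere, and its {\em energy density} is $|dF|^2=\sum_i|dF(u_i)|^2$, where $(u_i)$ is an orthonormal basis. Standard facts about Hadamard manifolds can be found in \cite{BH}.

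\begin{TA}
Let $Y$ be the universal cover of a closed Riemannian manifold with fundamental group $\Gamma$, and let $\Gamma$ act by isometries on an admissible $X$. Suppose that $f\colon Y\to X$ is a smooth equivariant map and that, for some constant $C$,
\[ d(fy,fy')\leq d(y,y')+C\qquad\text{for all } y,y'\in Y. \]
Then there is an equivariant Lipschitz map $F\colon Y\to X$ with $|dF|^2\leq n$ almost everywhere.
\end{TA}

The action on $X$ need not be discrete, and $Y$ can have any dimension. We begin with a reduction.

\begin{Lemma}\label{reduce}
Let $\Gamma_0\subseteq\Gamma$ be normal of finite index. Suppose that for each $\epsilon>0$ there is a $\Gamma_0$--equivariant Lipschitz map $F_\epsilon$ with $|dF_\epsilon|^2\leq n+\epsilon$ almost everywhere, and that $d(F_\epsilon y,fy)$ is bounded independently of $y$ and $\epsilon$. Then Theorem A holds.
\end{Lemma}

\begin{proof}
By the Arzel\`a--Ascoli Theorem, a subsequence converges uniformly as $\epsilon\to0$ to a $\Gamma_0$--equivariant Lipschitz map $F_0$. Energy is lower semicontinuous on each ball, so $|dF_0|^2\leq n$ almost everywhere. Let $F(y)$ be the center of mass of the points $\gamma^{-1}F_0(\gamma y)$, $\gamma\in\Gamma/\Gamma_0$. Then $F$ is $\Gamma$--equivariant. In a Hadamard manifold the squared distance between two centers of mass is at most the mean squared distance between corresponding points. Hence $F$ satisfies the same bound.
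\end{proof}

Fix $\kappa>1$. For a $1$--Lipschitz function $\phi$ on $X$, define
\[ \widehat\phi(y)=\sup_{y'\in Y}\bigl(\phi(fy')-\kappa\, d(y,y')\bigr). \]
The hypothesis on $f$ gives
\begin{equation}\label{hat}
\phi(fy)\leq\widehat\phi(y)\leq\phi(fy)+C,
\end{equation}
and shows that only points with $d(y,y')\leq C/(\kappa-1)$ matter in the supremum. So $\widehat\phi$ depends continuously on $\phi$, for uniform convergence on compact sets. The function $\widehat\phi$ is $\kappa$--Lipschitz. The operation $\phi\mapsto\widehat\phi$ is equivariant, preserves order, and commutes with adding constants.

\subsection{Walls}

In this subsection $X$ is of type (a) or (b). For a unit vector $e\in T_xX$, the {\em wall} $W_e=\exp_x(e^\perp)$ is a complete totally geodesic hypersurface. Let $\phi_e$ be the signed distance from $W_e$, positive on the side to which $e$ points. The next lemma says that a wall which is parallel transported moves everywhere at least as fast as it does at its base point.

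\begin{Lemma}\label{wall}
Let $x(s)$ be a unit speed geodesic, let $e(s)$ be a parallel unit vector field along it, and put $c=\langle x'(s),e(s)\rangle$. Then for $s\geq0$,
\[ c\,(\phi_{e(s)}-\phi_{e(0)})\leq -c^2s\ \text{ on } X,\qquad
c\,(\widehat\phi_{e(s)}-\widehat\phi_{e(0)})\leq -c^2s\ \text{ on } Y. \]
\end{Lemma}

\begin{proof}
Fix $z\in X$ and a parameter $s_0$. Write the nearest point to $z$ on $W_{e(s_0)}$ as $\exp_{x(s_0)}(r_0u)$, with $u\perp e(s_0)$ a unit vector, and extend $u$ to a parallel field $u(s)$. The geodesics $r\mapsto\exp_{x(s)}(ru(s))$ lie in the walls $W_{e(s)}$. Their variation field at $s_0$ is a Jacobi field $J$ with $J(0)=x'(s_0)$ and $J'(0)=0$.

The unit normal $\nu$ of the wall is parallel along the wall. In both cases (a) and (b) it is an eigenvector of the Jacobi operator, with eigenvalue $K(r)\leq0$. So $j=\langle J,\nu\rangle$ solves $j''=-Kj$ with $j(0)=c$ and $j'(0)=0$. Therefore $j(r_0)=tc$ for some $t\geq1$. By the first variation formula, the derivative of $\phi_{e(s)}(z)$ at $s_0$ is $-j(r_0)$. Integrating gives the first inequality.

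If $c>0$, this inequality reads $\phi_{e(s)}\leq\phi_{e(0)}-cs$. If $c<0$, it reads $\phi_{e(s)}\geq\phi_{e(0)}-cs$. Both are preserved by $\phi\mapsto\widehat\phi$.
\end{proof}

For $y\in Y$ define a continuous vector field on $X$ by
\[ V_y(x)=n\int_{S_xX}\widehat\phi_e(y)\,e\,de, \]
where $de$ is the invariant probability measure. Note that $n\int\langle\zeta,e\rangle^2de=|\zeta|^2$ for $\zeta\in T_xX$. Averaging Lemma \ref{wall} over $e$, we find that along every unit speed geodesic
\begin{equation}\label{mono}
\langle V_y(x(s)),x'(s)\rangle\leq\langle V_y(x(0)),x'(0)\rangle-s.
\end{equation}

\begin{Prop}
Theorem A holds for $X$ of type {\rm(a)} or {\rm(b)}.
\end{Prop}

\begin{proof}
Since $\phi_e$ vanishes at the base point of $e$, (\ref{hat}) gives $|V_y(fy)|\leq nC$. By (\ref{mono}), $V_y$ points inward along every sphere about $fy$ of radius greater than $nC$. So it has a zero, which is unique by (\ref{mono}). Call it $F(y)$. The map $F$ is equivariant, and $d(Fy,fy)\leq nC$.

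Fix $y$ and put $x=F(y)$. For $w\in T_yY$ write
\[ F(\exp_yw)=\exp_x\zeta(w),\qquad u_e(w)=\widehat\phi_e(\exp_yw)-\widehat\phi_e(y)\quad(e\in S_xX). \]
Apply (\ref{mono}) to $V_{\exp_yw}$ along the geodesic from $x$ to its zero. As $V_y(x)=0$, we get
\begin{equation}\label{zeta}
|\zeta(w)|^2\leq n\int u_e(w)\,\langle e,\zeta(w)\rangle\,de.
\end{equation}
In particular $|\zeta(w)|\leq n\kappa|w|$, so $F$ is Lipschitz.

Now suppose that $F$ is differentiable at $y$, with differential $L$. Then $\zeta(w)=Lw+o(|w|)$. Let $B_r\subseteq T_yY$ be the ball of radius $r$. For a Lipschitz function $u$, integration by parts gives
\[ \int_{B_r}u(w)\,w\,dw=\frac12\int_{B_r}(r^2-|w|^2)\,\nabla u\,dw. \]
Put $\sigma_r=\int_{B_r}w_1^2\,dw=\frac12\int_{B_r}(r^2-|w|^2)\,dw$. For $u=u_e$ the vector above has length at most $(\kappa+o(1))\sigma_r$ as $r\to0$, uniformly in $e$. Integrate (\ref{zeta}) over $B_r$, divide by $\sigma_r$, and let $r\to0$. The result is
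\[ |L|^2\leq n\kappa\int|L^{\ast}e|\,de\leq n\kappa\Bigl(\frac{|L|^2}{n}\Bigr)^{1/2}. \]
Thus $|L|^2\leq\kappa^2n$. Since $\kappa>1$ is arbitrary, Lemma \ref{reduce} applies.
\end{proof}

\subsection{Linear representations}

The remaining spaces do not have enough totally geodesic hypersurfaces. Write $X=G/K$, where $G$ is the simply connected complex group in case (c) and the given matrix group in case (d). Let $\mathfrak g=\mathfrak k+\mathfrak p$ be the Cartan decomposition, and identify $\mathfrak p$ with the tangent space at the base point. A normal subgroup $\Gamma_0$ of finite index in $\Gamma$ acts on $X$ through the adjoint group of $G$. The center of $G$ acts by scalars of modulus one in the representations below, so all the constructions are $\Gamma_0$--equivariant.

For complex groups we use $L^2$ inner products on spaces of holomorphic sections, as in \cite{D}, together with the simplest case of Berezin's trace inequality \cite{Bz}.

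\begin{Prop}
Theorem A holds for $X$ of type {\rm(c)}.
\end{Prop}

\begin{proof}
Let $V$ be a nontrivial irreducible holomorphic representation of $G$. Regard its highest weight $\chi$ as a linear form on a maximal abelian subspace $\mathfrak a\subseteq\mathfrak p$. Let $\mathcal C\subseteq V$ be the orbit of a highest weight vector, and let $\mathcal F=\mathcal C/\mathbb C^\ast$, a compact flag manifold. Each $x\in X$ determines, equivariantly, a Hermitian norm $|\cdot|_x$ on $V$ and a probability measure $\nu_x$ on $\mathcal F$, both invariant under the stabilizer of $x$. With respect to a fixed one of these measures, the logarithm of the density of $\nu_x$ is Lipschitz in $x$, uniformly on $\mathcal F$.

An element $A\in\mathfrak p$ acts on $V$ with operator norm at most $|\chi||A|$. Hence $b_w(x)=|\chi|^{-1}\log|w|_x$ is $1$--Lipschitz for each $w\in\mathcal C$.

Let $R_N$ be the space of restrictions to $\mathcal C$ of homogeneous polynomials of degree $N$, and put $D=\dim R_N$. This space is dual to the irreducible representation of highest weight $N\chi$. Let $\mathcal P$ be the symmetric space of Hermitian inner products on $R_N$, with the metric
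\[ \|\dot H\|^2=\frac1{4D}\tr\bigl((H^{-1}\dot H)^2\bigr). \]
For $x\in X$ and $y\in Y$ define points of $\mathcal P$ by
\[ H^0_x(s)=\int_{\mathcal F}|s(w)|^2e^{-2N|\chi|b_w(x)}\,d\nu_x,\qquad
H_y(s)=\int_{\mathcal F}|s(w)|^2e^{-2N|\chi|\widehat b_w(y)}\,d\nu_{fy}. \]
Both integrands are unchanged when $w$ is multiplied by a scalar.

The map $x\mapsto H^0_x$ is a $G$--equivariant totally geodesic embedding. Since $G$ is simple, it pulls the metric of $\mathcal P$ back to a multiple $c_N$ of the metric of $X$. To estimate $c_N$, let $(A_i)$ be an orthonormal basis of $\mathfrak p$ which contains a basis of $\mathfrak a$. Because $G$ is complex, $\sum A_i^2$ is the Casimir operator, so it acts on $R_N$ by a scalar. Taking traces shows that this scalar is $nc_N$. Each $A_i$ acts by a Hermitian operator. Evaluating on an extremal weight vector and keeping only the terms from $\mathfrak a$, we obtain
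\begin{equation}\label{cas}
nc_N\geq N^2|\chi|^2.
\end{equation}

The map $y\mapsto H_y$ is Lipschitz. By Fubini's Theorem, at almost every $y$ we may differentiate under the integral sign. For an orthonormal basis $(u_i)$ of $T_yY$, differentiating in the direction $u_i$ multiplies the integrand by a real function $h_i$ on $\mathcal F$, and
\[ \sum_ih_i^2\leq(2N|\chi|\kappa+C_1)^2 \]
almost everywhere. The constant $C_1$ comes from $\nu_{fy}$ and does not depend on $N$. Regard $R_N$ as a subspace of the $L^2$ space defining $H_y$, and let $P$ be the orthogonal projection onto it. Then $H^{-1}dH(u_i)=Ph_iP$, and $(Ph_iP)^2\leq Ph_i^2P$. Summing over $i$ and taking traces gives
\[ |dH|^2\leq(N|\chi|\kappa+C_1/2)^2. \]

Define $F(y)$ by requiring that $H^0_{F(y)}$ be the nearest point to $H_y$ in the image of $X$. Nearest point projection is $1$--Lipschitz, so (\ref{cas}) yields
\[ |dF|^2\leq n\Bigl(\kappa+\frac{C_1}{2N|\chi|}\Bigr)^2. \]
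By (\ref{hat}), the distance from $H_y$ to $H^0_{fy}$ is at most $N|\chi|C$. Therefore $d(Fy,fy)\leq\sqrt n\,C$. Take $N$ large and $\kappa$ close to $1$, and apply Lemma \ref{reduce}.
\end{proof}

In the last case we assign an ellipsoid to a star body by minimizing a moment. This is a relative of the barycenter map of \cite{BCG}. The point is that one particular exponent gives the sharp bound for the energy.

\begin{Prop}
Theorem A holds for $X$ of type {\rm(d)}.
\end{Prop}

\begin{proof}
Let $G$ act on $\R^k$ by its standard representation, so that $k=j$, $4j$ or $2j$, respectively. Then $X$ is totally geodesic in the space $\mathcal Q=SL_k(\R)/SO(k)$ of Euclidean norms $|\cdot|_x$ of determinant one. After rescaling $X$ and $Y$ by the same factor, we may assume that the metric is $|A|^2=\tr A^2$.

For $A\in\mathfrak p$ the operator norm is at most $a|A|$, where $a^2$ equals $(j-1)/j$, $(j-1)/4j$ or $1/2$, respectively. Indeed, the eigenvalues of $A$ always have sum zero; in the second case their multiplicities are divisible by four, and in the third they come in opposite pairs. In all three cases
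\begin{equation}\label{dim}
\tfrac12k(k+2)\,a^2=n.
\end{equation}
The function $b_w(x)=a^{-1}\log|w|_x$ is $1$--Lipschitz on $X$. Put $q=k+4$, and for $x\in\mathcal Q$ and $y\in Y$ let
\[ E(x,y)=\int_{\{w\,:\,\widehat b_w(y)\leq0\}}|w|_x^q\,dw. \]
By (\ref{hat}), $E(x,y)$ is within a fixed factor of the integral of $|w|_x^q$ over the unit ball of $|\cdot|_{fy}$. That integral tends to infinity with $d(x,fy)$. So $E(\cdot,y)$ attains its minimum within a distance of $fy$ which is bounded independently of $y$ and $\kappa$.

Fix $x$ and work in an orthonormal basis for $|\cdot|_x$. For a unit vector $\theta$ and a traceless symmetric matrix $A$, the first and second derivatives of $|e^{-tA}\theta|^q$ at $t=0$ are
\begin{equation}\label{der}
-q\langle A\theta,\theta\rangle\qquad\text{and}\qquad q(q-2)\langle A\theta,\theta\rangle^2+2q|A\theta|^2.
\end{equation}
Thus $E$ has positive definite Hessian in $x$, locally uniformly in $(x,y)$. Its derivatives in $x$ are locally Lipschitz in $y$. It follows that the minimum point $F_1(y)$ is unique and depends on $y$ in a locally Lipschitz way. By equivariance, $F_1$ is Lipschitz.

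At almost every $y$, the map $F_1$ and almost all of the functions $\widehat b_w$ are differentiable. Fix such a $y$ and take $x=F_1(y)$. In polar coordinates, $E(x',y)$ is a constant multiple of $\int|\theta|_{x'}^q\,d\nu$, where $\nu$ is the probability measure on the unit sphere of $|\cdot|_x$ with density proportional to $\exp(-(k+q)a\,\widehat b_\theta(y))$. The critical point equation says that $\int\theta\theta^{T}d\nu=I/k$. Hence $\int|A\theta|^2d\nu=|A|^2/k$.

Let $u\in T_yY$, and put $A=dF_1(u)$ and $\beta(\theta)=a\,d\widehat b_\theta(u)$. Differentiate the critical point equation in the direction $u$ and pair with $A$. By (\ref{der}), and since $q-2=k+2$ and $k+q=2(k+2)$,
\begin{align*}
(k+2)\int\langle A\theta,\theta\rangle^2d\nu+\frac2k|A|^2
&=-2(k+2)\int\langle A\theta,\theta\rangle\,\beta\,d\nu\\
&\leq(k+2)\int\langle A\theta,\theta\rangle^2d\nu+(k+2)\int\beta^2d\nu.
\end{align*}
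So $|A|^2\leq\frac12k(k+2)\int\beta^2d\nu$. Summing over an orthonormal basis of $T_yY$ and using (\ref{dim}), we get $|dF_1|^2\leq\kappa^2n$. Compose $F_1$ with the nearest point projection $\mathcal Q\to X$ and apply Lemma \ref{reduce}.
\end{proof}

This completes the proof of Theorem A.

\subsection{Examples and questions}

\begin{Example}
The constant in Theorem A is optimal. Take $Y=X$, with $\Gamma$ acting freely and cocompactly and $f$ the identity. The identity is harmonic, so it minimizes energy among equivariant maps, and its energy density is $n$.
\end{Example}

\begin{Example}
Let $Z$ be a Zoll sphere which is not round, with geodesics of length $2\pi$, and let $\Sigma$ be a closed hyperbolic surface. The geodesic flows of $Z$ and $S^2$ are conjugate. By Theorem B below, those of $\Sigma\times Z$ and $\Sigma\times S^2$ are not.
\end{Example}

\begin{Example}
Let $N$ be a closed manifold with admissible universal cover. Any homomorphism from $\pi_1N$ to the isometry group of a closed manifold $Z$ of positive dimension defines a flat $Z$--bundle over $N$, with a metric which is locally a product. Theorem B shows that all of these are conjugacy rigid.
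\end{Example}

We do not know the answer to either of the following.

\begin{QA}
Does Theorem A hold for every Hadamard manifold $X$, or at least for every symmetric space of noncompact type?
\end{QA}

\begin{QB}
Is every nontrivial Riemannian product of closed manifolds conjugacy rigid?
\end{QB}

\section{Conjugacy rigidity in the presence of a curved factor}

The following data are fixed for the rest of the paper.

{\em Let $X$ be an admissible Hadamard manifold of dimension $n$, and let $Z$ be any complete simply connected Riemannian manifold of positive dimension. Let $\Gamma\subseteq \operatorname{Isom}(X)\times \operatorname{Isom}(Z)$ act freely, properly discontinuously and cocompactly on $X\times Z$. Put $M_0=(X\times Z)/\Gamma$ and $m=\dim M_0$.}

{\em Let $M$ be a closed Riemannian manifold with universal cover $Y$, and let $\Phi\colon SM\to SM_0$ be a $C^1$ conjugacy.}

\begin{TB}
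$M$ is isometric to $M_0$.
\end{TB}

Clearly $\dim M=m$. As $m\geq3$, the spheres in $SM$ and $SM_0$ are simply connected. So $\Phi$ identifies $\pi_1M$ with $\Gamma$ and lifts to an equivariant conjugacy $SY\to S(X\times Z)$, which we also call $\Phi$. All geodesic flows are denoted by $g_t$.

For a unit vector $v$ tangent to $X\times Z$, let $\mu(v)\in[0,1]$ be the length of its $X$--component. This is a flow invariant function on $SM_0$, and $\mu^2$ is smooth. We use the same letter for $\mu\circ\Phi$.

\subsection{The mean square drift}

The mean of $\mu^2$ over $SM_0$ is $n/m$. We want to show that the same holds over $SM$.

\begin{Lemma}\label{shear}
If $\alpha$ is a continuous flow invariant $(2m-2)$--form on $SM_0$, then $d(\mu^2)\wedge\alpha=0$.
\end{Lemma}

\begin{proof}
It is enough to work on the dense open set where $0<\mu<1$. It is covered by $(0,1)\times SX\times SZ$, on which
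\[ g_t(\mu,w,u)=\bigl(\mu,\ g_{\mu t}w,\ g_{t\sqrt{1-\mu^2}}\,u\bigr). \]
The contact form of $SX$ pulls back to a $\Gamma$--invariant $1$--form $\eta$, and $g_t^\ast\eta=\eta+t\,d\mu$. Let $\omega$ be the Liouville volume form of $SM_0$, and write $\eta\wedge\alpha=p\,\omega$ and $d\mu\wedge\alpha=r\,\omega$. Then $p\circ g_t=p+tr$. But $p$ is bounded on each level set of $\mu$, since these are compact. Hence $r=0$.
\end{proof}

The next proof refines the argument in \cite{CK} that a conjugacy preserves the total volume.

\begin{Prop}\label{mean}
The mean of $\mu^2$ with respect to the Liouville measure of $SM$ is $n/m$.
\end{Prop}

\begin{proof}
Let $\theta$ be the contact form of $SM_0$, let $\theta'$ be the pullback by $\Phi^{-1}$ of the contact form of $SM$, and let $R$ be the geodesic vector field on $SM_0$. The form $\theta'$ is continuous and has a continuous weak exterior derivative. The Leibniz rule and Stokes' Theorem hold for such forms, by mollification. Both $\theta$ and $\theta'$ are flow invariant and take the value $1$ on $R$, and $R$ lies in the kernels of $d\theta$ and $d\theta'$.

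Put $\omega=\theta\wedge(d\theta)^{m-1}$ and $\omega'=\theta'\wedge(d\theta')^{m-1}$, and let
\[ \beta=\theta'-\theta,\qquad Q=\sum_{i=0}^{m-2}(d\theta')^i\wedge(d\theta)^{m-2-i},\qquad \alpha=\theta\wedge\beta\wedge Q. \]
A form of top degree whose contraction with $R$ vanishes is zero. This applies to $\beta\wedge(d\theta')^{m-1}$ and to $d\theta\wedge\beta\wedge Q$. Therefore
\[ \omega'-\omega=\theta\wedge d\beta\wedge Q=-d\alpha. \]
So $\int h\,\omega'-\int h\,\omega=\int dh\wedge\alpha$ for every smooth function $h$. The right side vanishes for $h=1$, and by Lemma \ref{shear} it vanishes for $h=\mu^2$. Since $\omega'$ is nowhere zero and has the same integral as $\omega$, the measure it defines is the image of the Liouville measure of $SM$.
\end{proof}

\subsection{The splitting of $Y$}

Since $X$ is contractible, there is a smooth equivariant map $f\colon Y\to X$. For $v\in SY$, let $c_v$ be the geodesic with initial vector $v$. Let $\bar c_v$ be the $X$--component of the geodesic with initial vector $\Phi(v)$; it is a geodesic of speed $\mu(v)$. By the compactness of $SM$, for every continuous equivariant map $F\colon Y\to X$ there is a constant $C_F$ such that
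\begin{equation}\label{track}
d\bigl(F(c_v(t)),\bar c_v(t)\bigr)\leq C_F\qquad\text{for all } v \text{ and } t.
\end{equation}
Apply this to $f$ and a minimizing geodesic from $y$ to $y'$. It gives $d(fy,fy')\leq d(y,y')+2C_f$. So Theorem A provides an equivariant Lipschitz map $F$ with $|dF|^2\leq n$ almost everywhere.

\begin{Lemma}\label{affine}
The map $F$ is smooth, $\nabla dF=0$, and $|dF(v)|=\mu(v)$ for all $v\in SY$.
\end{Lemma}

\begin{proof}
Let $\|\cdot\|$ be the $L^2$ norm for the normalized Liouville measure on $SM$. For $T>0$, the function $\delta_T(v)=d(F(c_v(0)),F(c_v(T)))$ descends to $SM$. By (\ref{track}) and the triangle inequality,
\[ kT\mu-2C_F\leq\delta_{kT}\leq\sum_{i=0}^{k-1}\delta_T\circ g_{iT}. \]
Take norms, divide by $k$ and let $k\to\infty$. By Proposition \ref{mean},
\[ \|\delta_T\|^2\geq T^2\|\mu\|^2=T^2n/m. \]
On the other hand, the Cauchy--Schwarz inequality gives
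\begin{equation}\label{cs}
\delta_T(v)^2\leq T\int_0^T|(F\circ c_v)'(t)|^2\,dt.
\end{equation}
The flow preserves Liouville measure, and the mean of $|dF(v)|^2$ over a unit sphere is $|dF|^2/m$. So the mean of the right side of (\ref{cs}) is at most $T^2n/m$. Hence equality holds in (\ref{cs}) for almost every $v$. For these $v$, the curve $F\circ c_v$ is a constant speed geodesic on $[0,T]$. By continuity, this is true for all $v$ and all $T$.

At a point $y$ where $F$ is differentiable, it follows that $F\circ\exp_y=\exp_{Fy}\circ\, dF_y$. Such points are dense and the injectivity radius of $Y$ is positive, so $F$ is smooth. As it preserves geodesics, $\nabla dF=0$. Finally, by (\ref{track}), the geodesics $F\circ c_v$ and $\bar c_v$ of $X$ stay a bounded distance apart. Thus they have the same speed.
\end{proof}

\begin{Prop}\label{split}
There is an isometric splitting $Y=X\times Z'$ in which $F$ is the first projection. The group $\Gamma$ acts on each factor, and its action on $X$ is the given one.
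\end{Prop}

\begin{proof}
The field of symmetric endomorphisms $\Pi=dF^\ast dF$ is parallel and has rank at most $n$. Since $\langle\Pi v,v\rangle=\mu(v)^2$ for unit $v$, its eigenvalues lie in $[0,1]$. By Proposition \ref{mean} its trace is $n$. So $\Pi$ is an orthogonal projection of rank $n$.

By the de Rham Theorem, $Y=X'\times Z'$, with $X'$ tangent to the image of $\Pi$. The map $F$ factors through a local isometry $X'\to X$. This is an isometry, because $X'$ is complete and $X$ is simply connected. The last assertion follows from the equivariance of $F$.
\end{proof}

\subsection{Chains of asymptotic vectors}

To compare $Z$ with $Z'$ we need one fact about $X$. Let $\sim$ be the equivalence relation on $SX$ generated by the following two rules: $w\sim g_tw$; and $w_1\sim w_2$ if $d(g_tw_1,g_tw_2)\to0$ as $t\to+\infty$ or as $t\to-\infty$. Two unit vectors are {\em parallel} if their geodesics stay a bounded distance apart.

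\begin{Lemma}\label{chain}
There is a nonempty set $\mathcal W\subseteq SX$ which is invariant under all isometries, contains every vector parallel to one of its members, and lies in a single equivalence class.
\end{Lemma}

\begin{proof}
First suppose that $X$ is symmetric, and let $G$ be the identity component of its isometry group. Let $\mathcal W$ consist of the unit vectors which point, in their Weyl chamber, in the direction of the sum of the positive roots. This set is invariant under all isometries, is closed under parallelism, and is a single $G$--orbit. Fix $w\in\mathcal W$. The elements $\gamma\in G$ with $\gamma w\sim w$ form a subgroup. It contains the two opposite horospherical subgroups determined by $w$, and these generate the simple group $G$. So $\mathcal W$ lies in one class.

Now suppose that $X$ is a surface with curvature $K\not\equiv0$. Let $\mathcal W$ consist of the $w$ such that $K(c_w(t))$ does not tend to zero as $t\to+\infty$, nor as $t\to-\infty$. The geodesic flow on the compact space $(SX\times Z)/\Gamma$ preserves a smooth measure. By Poincar\'e recurrence, $\mathcal W$ has positive measure. A geodesic tangent to $\mathcal W$ bounds no flat strip, so $\mathcal W$ is closed under parallelism.

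We claim that if $w\in\mathcal W$ and $c_{w_1}(+\infty)=c_w(+\infty)$, then $w_1\sim w$. The distance from $c_w(t)$ to the line $c_{w_1}(\R)$ decreases to a limit $\delta$. Choose $t_i\to\infty$ with $K(c_w(t_i))\leq-\epsilon<0$. Move the points $c_w(t_i)$ into a compact set by elements of $\Gamma$, and pass to a limit. We obtain two lines at constant distance $\delta$, one of which passes through a point where $K<0$. By the Flat Strip Theorem, $\delta=0$. After a shift of parameter the two geodesics then converge to each other, together with their tangent vectors. This proves the claim, and the same argument applies at $-\infty$.

The surface $X$ is cocompact and contains no flat plane, so any two distinct points at infinity are joined by a geodesic \cite[II.9.33]{BH}. Given $w_1,w_2\in\mathcal W$ with $c_{w_1}(-\infty)\neq c_{w_2}(+\infty)$, the geodesic joining these two points shows that $w_1\sim w_2$. If the two points coincide, go through a third vector of $\mathcal W$ neither of whose endpoints is that point. One exists because $\mathcal W$ has positive measure.
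\end{proof}

\subsection{Proof of Theorem B}

We now regard $\Psi=\Phi^{-1}$ as a map $S(X\times Z)\to S(X\times Z')$. It is equivariant, and hence uniformly continuous. By Lemma \ref{affine} it preserves the length of the $X$--component, and so also the length of the other component. In particular it restricts to a homeomorphism between the sets where $\mu=1$, which we write as
\[ SX\times Z\to SX\times Z',\qquad (w,z)\mapsto\bigl(w',h_w(z)\bigr). \]
Here $w'$ depends on $(w,z)$, and by (\ref{track}) it is parallel to $w$. Since $\Psi$ commutes with the flows and with $\Gamma$, we have $h_{g_tw}=h_w$ and $h_{\gamma w}(\gamma z)=\gamma h_w(z)$.

\begin{Lemma}\label{slow}
Each map $h_w\colon Z\to Z'$ is $1$--Lipschitz. If $w_1\sim w_2$, then $h_{w_1}=h_{w_2}$.
\end{Lemma}

\begin{proof}
Let $u$ be the initial unit vector of a minimizing geodesic of length $T$ from $z_0$ to $z_1$ in $Z$. For small $s>0$ put
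\[ v_s=(\sqrt{1-s^2}\,w,\ su),\qquad t_s=T/s. \]
The geodesic with initial vector $\Psi(v_s)$ has speed $s$ in $Z'$. So the $Z'$--coordinates of the base points of $\Psi(v_s)$ and $\Psi(g_{t_s}v_s)$ are at distance at most $T$.

Now $v_s$ is within $O(s)$ of $(w,z_0)$, and $g_{t_s}v_s$ is within $O(s)$ of $(w_s,z_1)$, where $w_s$ lies on the orbit of $w$. Recall that $h_{w_s}=h_w$. By uniform continuity, the two $Z'$--coordinates converge to $h_w(z_0)$ and $h_w(z_1)$ as $s\to0$. Thus $d(h_w(z_0),h_w(z_1))\leq T$.

If $d(g_tw_1,g_tw_2)\to0$, then by uniform continuity the distance between $h_{w_1}(z)=h_{g_tw_1}(z)$ and $h_{w_2}(z)=h_{g_tw_2}(z)$ tends to zero. So these two points coincide, which gives the second assertion.
\end{proof}

Let $\mathcal W$ be as in Lemma \ref{chain}. By Lemma \ref{slow}, the maps $h_w$ with $w\in\mathcal W$ are all equal to one $1$--Lipschitz map $h\colon Z\to Z'$. It is $\Gamma$--equivariant, because $\mathcal W$ is $\Gamma$--invariant. The same reasoning, applied to $\Phi$, gives a $1$--Lipschitz map $h'\colon Z'\to Z$. If $w\in\mathcal W$, then also $w'\in\mathcal W$, and so $h'\circ h$ is the identity. By symmetry, so is $h\circ h'$. Hence $h$ is an isometry, and
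\[ \mathrm{id}\times h\colon X\times Z\to X\times Z'=Y \]
is a $\Gamma$--equivariant isometry. It descends to an isometry $M_0\to M$. This proves Theorem B.

\begin{Remark}
The differentiability of $\Phi$ was used only in Proposition \ref{mean}. So Theorem B also holds for a homeomorphism which conjugates the flows and preserves the normalized Liouville measures.
\end{Remark}

\begin{thebibliography}{BCG}

\bibitem[Be]{Be} {\bf A\,L Besse}, {\it Manifolds all of whose geodesics are closed}, Springer--Verlag (1978)

\bibitem[Bz]{Bz} {\bf F\,A Berezin}, {\it Covariant and contravariant symbols of operators}, Math. USSR Izv. 6 (1972) 1117--1151

\bibitem[BCG]{BCG} {\bf G Besson}, {\bf G Courtois}, {\bf S Gallot}, {\it Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995) 731--799

\bibitem[BH]{BH} {\bf M Bridson}, {\bf A Haefliger}, {\it Metric spaces of non-positive curvature}, Springer--Verlag (1999)

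\bibitem[BI1]{BI1} {\bf D Burago}, {\bf S Ivanov}, {\it Riemannian tori without conjugate points are flat}, Geom. Funct. Anal. 4 (1994) 259--269

\bibitem[BI2]{BI2} {\bf D Burago}, {\bf S Ivanov}, {\it Boundary rigidity and filling volume minimality of metrics close to a flat one}, Ann. of Math. 171 (2010) 1183--1211

\bibitem[BI3]{BI3} {\bf D Burago}, {\bf S Ivanov}, {\it Area minimizers and boundary rigidity of almost hyperbolic metrics}, Duke Math. J. 162 (2013) 1205--1248

\bibitem[C]{C} {\bf C Croke}, {\it Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. 65 (1990) 150--169

\bibitem[CEK]{CEK} {\bf C Croke}, {\bf P Eberlein}, {\bf B Kleiner}, {\it Conjugacy and rigidity for nonpositively curved manifolds of higher rank}, Topology 35 (1996) 273--286

\bibitem[CK]{CK} {\bf C Croke}, {\bf B Kleiner}, {\it Conjugacy and rigidity for manifolds with a parallel vector field}, J. Diff. Geom. 39 (1994) 659--680

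\bibitem[D]{D} {\bf S\,K Donaldson}, {\it Scalar curvature and projective embeddings, II}, Quart. J. Math. 56 (2005) 345--356

\bibitem[O]{O} {\bf J-P Otal}, {\it Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990) 151--162

\end{thebibliography}
\end{document}
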